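\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm d}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Co}{\mathcal C}
\newcommand{\Jac}{\mathcal J}
\newcommand{\pv}{\mathrm{p.v.}\!}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\begin{document}

\title[Non-local minimal graphs and Bernstein's theorem]{Non-local minimal graphs and\\ the failure of Bernstein's theorem}
\author{Claude}
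\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth, non-affine entire solutions of the non-local minimal surface equation of order $s$ on $\R^n$. They exist for every $s\in(0,1)$ if $n\ge18$, and for $s$ close to $1$ if $n\ge8$. In the second case the dimension is optimal. The construction rests on a comparison principle for functions which are odd across the Simons cone, on a decay estimate for minimal sets lying on one side of this cone, and on explicit barriers.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Bernstein problem}

Bernstein's problem asks whether a minimal graph over the whole of $\R^n$ must be a hyperplane. The answer is positive for $n\le7$, the last step being due to Simons~\cite{S68}, and negative for $n\ge8$, by the example of Bombieri, De Giorgi and Giusti (BDG)~\cite{BDG69}.

\emph{Non-local minimal surfaces} were introduced by Caffarelli, Roquejoffre and Savin~\cite{CRS10} as the minimizers of the fractional perimeter of order $s\in(0,1)$. For the graph of $u\colon\R^n\to\R$, the Euler--Lagrange equation reads
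\begin{equation}\label{eq:main}
\Hs u(x)=\pv\int_{\R^n}\int_0^{u(x)-u(y)}\frac{\de\tau\de y}{(|x-y|^2+\tau^2)^{\frac{n+1+s}2}}=0 .
\end{equation}
The \emph{non-local Bernstein problem} asks whether entire solutions of~\eqref{eq:main} must be affine.

Figalli and Valdinoci~\cite{FV17} proved that entire non-local minimal graphs are flat whenever $\R^n$ contains no singular minimizing cone. This covers $n\le2$ for all $s$ by~\cite{SV13}, and $n\le7$ for $s$ close to $1$ by~\cite{CV13}. Flatness is also known in all dimensions under bounds on the partial derivatives~\cite{FaV19,CFL21}.

In the opposite direction, the available evidence concerns the \emph{stability} of cones. Non-local Lawson cones were studied by D\'avila, del Pino and Wei~\cite{DPW18} and recently by Gui, Qian, Wei and Zhao~\cite{GQWZ26}, while Felipe-Navarro and Sanz-Perela~\cite{FS20b} showed that the Simons cone is stable for all $s$ in even dimensions $n\ge14$. To our knowledge, no non-affine entire solution of~\eqref{eq:main} was known, for any $n$ or $s$.

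\subsection{Main results}

We show that the non-local Bernstein problem has a negative answer for every order $s$.

\begin{theorem}[Non-affine entire solutions]\label{res:main}
There exists $s_0\in(0,1)$ with the following property. Assume that either
\begin{enumerate}[label=(\alph*)]
\item $n\ge18$ and $s\in(0,1)$, or
\item $n\ge8$ and $s\in(s_0,1)$.
\end{enumerate}
Then \eqref{eq:main} has a non-affine solution $u\in C^\infty(\R^n)$, whose subgraph minimizes the fractional perimeter in every ball of $\R^{n+1}$.
\end{theorem}

Together with~\cite{FV17,CV13}, part (b) identifies the critical dimension near $s=1$.

\begin{corollary}[Critical dimension]
For $s$ sufficiently close to $1$, all entire non-local minimal graphs over $\R^n$ are hyperplanes if and only if $n\le7$.
\end{corollary}

We do not claim that the dimension in (a) is optimal. In particular, the case $8\le n\le17$, $s\le s_0$ is not decided here.

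Our scheme resembles that of the high-fidelity theorem of Bessas and Stefani~\cite{BS22} for non-local denoising. They derive a \emph{comparison principle} from the positivity of the kernel, and then identify a minimizer by trapping it between barriers which exhaust a given set and its complement. Here the positive kernel is the odd part of the fractional one. The barriers are the dilations of one graph, and they exhaust the two sides of the cylinder over the Simons cone. As in their proof of the isoperimetric inequality, the main estimate is first obtained for integrable kernels and then superposed.

The BDG construction needs a subsolution and a much more delicate supersolution. We only use a subsolution. Following an idea of Simon~\cite{S89} from the local case, we rescale the solutions of Dirichlet problems so that their limit is neither a hyperplane nor a vertical cylinder. This limit might take the values $\pm\infty$. We show that, if it did, then it would be trapped by all the barriers, and so it would be the vertical cylinder after all.

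\subsection{Organization of the paper}

Section~\ref{sec:prel} recalls what we need about non-local minimal sets. Section~\ref{sec:cone} contains the comparison principle and the decay estimate. In Section~\ref{sec:entire} we obtain an entire solution from a barrier. The barriers are exhibited in Section~\ref{sec:barriers}.

\section{Non-local minimal sets}\label{sec:prel}

In this section, we fix the notation and state the results taken from the literature.

\subsection{Perimeter and curvature}

For $E\subset\R^N$ and a bounded open set $\Omega$, let
\[
P_s(E;\Omega)=\left(\int_{E\cap\Omega}\int_{E^c}+\int_{E\setminus\Omega}\int_{E^c\cap\Omega}\right)\frac{\de X\de Y}{|X-Y|^{N+s}} .
\]
A set $E$ with $P_s(E;\Omega)<+\infty$ is \emph{minimal in $\Omega$} if $P_s(E;\Omega)\le P_s(E';\Omega)$ whenever $E'\setminus\Omega=E\setminus\Omega$. It is a \emph{supersolution in $\Omega$} if this holds for all such $E'$ containing $E$. It is \emph{minimal} if it is minimal in every ball. Boundaries are understood in the measure-theoretic sense, and minimal sets are identified with their measure-theoretic interior. The \emph{non-local mean curvature} at $X\in\partial E$ is
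\[
H_E(X)=\pv\int_{\R^N}\frac{\chi_{E^c}(Y)-\chi_E(Y)}{|X-Y|^{N+s}}\de Y .
\]

\begin{theorem}[Properties of minimal sets]\label{res:known}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item If $E_j$ is minimal in $B_{R_j}$ and $R_j\to+\infty$, then a subsequence converges in $L^1_{\rm loc}$ to a minimal set, and the boundaries converge locally in the Hausdorff sense.
\item A set $P$ is minimal if and only if $P\times\R$ is minimal.
\item If $P$ is minimal and $\partial P\ne\emptyset$, then every limit of $P/R_j$ with $R_j\to+\infty$ is a non-empty minimal cone.
\item If $E$ is a supersolution near $X\in\partial E$ and contains a ball tangent at $X$, then $H_E(X)\ge0$.
\item If minimal sets $E_j$ converge to $E$, and $\partial E$ is smooth in an open set, then on compact subsets of this open set $\partial E_j$ is eventually a normal graph over $\partial E$ which tends to zero with all its derivatives.
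\end{enumerate}
\end{theorem}

Properties (i)--(iv) are proved in~\cite{CRS10} (for (iii), also see~\cite{FV17}). Property (v) combines the improvement of flatness of~\cite{CRS10} with the higher-order estimates of~\cite{BFV14}.

We use (iv) in the following form. Let $U$ be of class $C^2$ near $X\in\partial U\cap\partial E$, and let $E$ be a supersolution containing $U$ near $X$. Then
\begin{equation}\label{eq:touch_in}
H_U(X)\ge2\int_{\R^N}\frac{\chi_E(Y)-\chi_U(Y)}{|X-Y|^{N+s}}\de Y .
\end{equation}
Passing to complements, if $P\subset U$ is minimal and $X\in\partial P\cap\partial U$, then
\begin{equation}\label{eq:touch_out}
H_U(X)+2\int_{U\setminus P}\frac{\de Y}{|X-Y|^{N+s}}\le0 .
\end{equation}

\subsection{Graphs}

For $v\colon\R^n\to[-\infty,+\infty]$, let $E_v=\{(x,\tau)\in\R^{n+1}:\tau<v(x)\}$. We also set
\[
K(z,\tau)=(|z|^2+\tau^2)^{-\frac{n+1+s}2},\qquad g(z,h)=\int_0^hK(z,\tau)\de\tau .
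\]
Since $|g(z,h)|\le C|z|^{-n-s}$, the quantity $\Hs u$ in~\eqref{eq:main} is defined for every $u\in C^2(\R^n)$, with no growth condition, and $H_{E_u}(x,u(x))=2\Hs u(x)$. If $\gamma^N_t$ is the centered Gaussian density on $\R^N$ with covariance $tI$, then
\begin{equation}\label{eq:gauss}
K(z,\tau)=c_{n,s}\int_0^{+\infty}\gamma^n_t(z)\,\gamma^1_t(\tau)\,\frac{\de t}{t^{1+s/2}},\qquad c_{n,s}>0 .
\end{equation}

\begin{theorem}[Properties of minimal graphs]\label{res:graphs}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item Let $F\in C(\R^n)$ and $R>0$. There is a unique set which agrees with $E_F$ outside $B_R\times\R$ and is minimal in $B_R\times(-T,T)$ for all $T>0$. It is the subgraph of a function which is smooth and uniformly continuous in $B_R$.
\item If $v\colon\R^n\to\R$ is locally bounded and $E_v$ is minimal, then $v\in C^\infty(\R^n)$ and $\Hs v=0$.
\end{enumerate}
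\end{theorem}

For (i), see~\cite{DSV16,L18,CL21}. Interior smoothness, and thus (ii), is due to Cabr\'e and Cozzi~\cite{CC19}. The solution in (i) may jump across $\partial B_R$.

\section{The Simons cone}\label{sec:cone}

In this section, we study sets which have the symmetries of the Simons cone. From now on $n=2m$ with $m\ge2$.

\subsection{Odd functions}

For $x=(x_1,x_2)\in\R^m\times\R^m$, we write $r_i=|x_i|$, $x^*=(x_2,x_1)$ and
\[
\sigma=\frac{r_1+r_2}{\sqrt2},\qquad d=\frac{r_1-r_2}{\sqrt2},\qquad O=\{d>0\},\qquad\Co=\partial O .
\]
Thus $\Co$ is the \emph{Simons cone}, $d$ is the signed distance from it, and $\sigma\le|x|\le\sqrt2\,\sigma$. By symmetry, $H_O=0$ on $\Co\setminus\{0\}$. We call a function $v$ \emph{odd} if it depends on $(r_1,r_2)$ only and $v(x^*)=-v(x)$, up to negligible sets.

Let $\bar K(x,y,\tau)$ and $\bar g(x,y,h)$ be the averages of $K(x-Qy,\tau)$ and $g(x-Qy,h)$ over $Q\in\mathrm O(m)\times\mathrm O(m)$. We also let
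\begin{equation}\label{eq:phi}
\varphi(z)=\frac1{|S^{m-1}|}\int_{S^{m-1}}e^{z\omega_1}\de\omega=\sum_{j\ge0}c_jz^{2j},\qquad c_j>0 .
\end{equation}
The next inequality is a version of the kernel inequality of~\cite{FS20a}.

\begin{lemma}[Positivity of the odd kernel]\label{res:positive}
If $x,y\in O$ and $|\tau|\le|\tau'|$, then $\bar K(x,y,\tau)>\bar K(x,y^*,\tau')$.
\end{lemma}

\begin{proof}
Let $\varrho_i=|y_i|$. The average of $\gamma^n_1(x-Qy)$ is a constant times $e^{-(|x|^2+|y|^2)/2}\varphi(r_1\varrho_1)\varphi(r_2\varrho_2)$, and
\[
\varphi(r_1\varrho_1)\varphi(r_2\varrho_2)-\varphi(r_1\varrho_2)\varphi(r_2\varrho_1)
=\sum_{i<j}c_ic_j\big(r_1^{2j}r_2^{2i}-r_1^{2i}r_2^{2j}\big)\big(\varrho_1^{2j}\varrho_2^{2i}-\varrho_1^{2i}\varrho_2^{2j}\big)>0 .
\]
By scaling, the same holds for all $\gamma^n_t$. Now use~\eqref{eq:gauss} and $\gamma^1_t(\tau)\ge\gamma^1_t(\tau')$.
\end{proof}

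\subsection{Comparison principle}

Two distinct odd functions are never ordered on the whole space. Lemma~\ref{res:positive} allows us to compare them on $O$ only.

\begin{theorem}[Comparison for odd functions]\label{res:comparison}
Let $v\colon\R^n\to[-\infty,+\infty]$ and $f\in C^2(\R^n)$ be odd, with $f\ge0$ and $v\ge f-\delta$ in $O$ for some $\delta>0$. Let $x\in O$ be such that $X=(x,f(x)-\delta)\in\partial E_v$ and $E_v$ is a supersolution near $X$. Then $\Hs f(x)>0$.
\end{theorem}

\begin{proof}
Let $a=f(x)$. By~\eqref{eq:touch_in} with $U=E_{f-\delta}$,
\[
\Hs f(x)\ge\int_{\R^n}\big[g(x-y,a-f(y))-g(x-y,a-\delta-v(y))\big]\de y .
\]
The integrand is non-negative on $O$ and integrable on $O^c$. We may therefore average it and use oddness. Setting $\Phi_y(a,b)=\bar g(x,y,a-b)+\bar g(x,y^*,a+b)$, we get
\[
\Hs f(x)\ge\int_O\big[\Phi_y(a,f(y))-\Phi_y(a-\delta,v(y))\big]\de y .
\]
We claim that this integrand is positive a.e. If $v(y)\le f(y)$, then
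\[
a-\delta-v(y)\le a-f(y),\qquad a-\delta+v(y)<a+f(y),
\]
and the claim holds because $\bar g$ is strictly increasing in its last variable. If $v(y)>f(y)$, we note that, for $a,b\ge0$,
\[
\partial_b\Phi_y(a,b)=-\bar K(x,y,a-b)+\bar K(x,y^*,a+b)<0
\]
by Lemma~\ref{res:positive}. Hence $\Phi_y(a-\delta,v(y))\le\Phi_y(a,v(y))<\Phi_y(a,f(y))$.
\end{proof}

\subsection{The Jacobi operator}

Let $\nu=\nabla d$ be the unit normal to $\Co\setminus\{0\}$. Then $\nu(x)\cdot\nu(y)=\frac{x\cdot y}{|x||y|}$. The \emph{Jacobi operator} of the cone is
\[
\Jac\phi(x)=\pv\int_\Co\frac{\phi(y)-\phi(x)\,\nu(x)\cdot\nu(y)}{|x-y|^{n+s}}\de y ,
\]
where integrals on $\Co$ are taken with respect to surface measure. We only apply it to functions of $\sigma=|x|$. If $\phi\in C^\infty_c((0,+\infty))$ and $O_{\eps\phi}=\{d>\eps\phi(\sigma)\}$, then the linearization formula for the non-local mean curvature~\cite{DPW18} gives
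\begin{equation}\label{eq:linear}
H_{O_{\eps\phi}}=2\eps\,\Jac\phi(\sigma)+o(\eps)\quad\text{on }\partial O_{\eps\phi}
\end{equation}
as $\eps\to0$, uniformly for $\sigma\in\supp\phi$. By homogeneity,
\[
\Jac\sigma^{-\beta}=\Lambda(\beta)\,\sigma^{-\beta-1-s}\qquad\text{for }0\le\beta\le\beta_0=\frac{n-2-s}2 .
\]

\begin{lemma}[Behavior of $\Lambda$]\label{res:symbol}
The following hold:
\begin{enumerate}[label=(\roman*)]
\item $\Lambda$ is continuous and strictly decreasing on $[0,\beta_0]$;
\item if $n\ge6$, then $\Lambda(1)>0$;
\item if $n=8$ and $s$ is close to $1$, then $\Lambda(3/2)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x\in\Co$ with $|x|=1$. We average the integral defining $\Lambda(\beta)-\Lambda(0)$ with its transform under $y\mapsto y/|y|^2$. This gives
\[
\Lambda(\beta)-\Lambda(0)=\int_\Co\frac{\cosh\big((\beta_0-\beta)\log|y|\big)-\cosh\big(\beta_0\log|y|\big)}{|y|^{\beta_0}\,|x-y|^{n+s}}\de y ,
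\]
and (i) follows.

For (ii), we apply the divergence theorem on $\Co$ to the tangent field $|x-y|^{2-n-s}\,y/|y|$. The fluxes through $\partial B_\eps$, $\partial B_\eps(x)$ and $\partial B_{1/\eps}$ are $O(\eps^{n-2})$, $O(\eps^{1-s})$ and $O(\eps^s)$, respectively. Hence
\[
\pv\int_\Co\frac{|y|^2-x\cdot y}{|y|\,|x-y|^{n+s}}\de y=\frac{n-2}{n+s-2}\int_\Co\frac{\de y}{|y|\,|x-y|^{n+s-2}} .
\]
Since $1-x\cdot y=|x-y|^2-(|y|^2-x\cdot y)$, we obtain
\[
\Lambda(1)=\pv\int_\Co\frac{1-x\cdot y}{|y|\,|x-y|^{n+s}}\de y=\frac s{n+s-2}\int_\Co\frac{\de y}{|y|\,|x-y|^{n+s-2}}>0 .
\]

Finally, a Taylor expansion at $x$ shows that $(1-s)\Jac\phi(x)$ tends to a positive multiple of $\Delta_\Co\phi(x)+|\nabla_\Co\nu|^2\phi(x)$ as $s\to1^-$. For $n=8$ and $\phi=\sigma^{-\beta}$, this quantity is $\beta(\beta-5)+6$, which equals $3/4$ at $\beta=3/2$.
\end{proof}

\subsection{Minimal sets on one side of the cone}

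The following result shows that a symmetric minimal set contained in $O$ approaches the cone at a definite rate.

\begin{theorem}[Decay]\label{res:decay}
Let $P\subset O$ be minimal and invariant under $\mathrm O(m)\times\mathrm O(m)$, with $P\ne\emptyset$ and $P\ne O$. Then $P/R\to O$ as $R\to+\infty$ and, for large $\sigma$, the set $P$ is given by $d>w(\sigma)$ with $w$ smooth and positive. Moreover, if $\beta\in(0,\beta_0)$ and $\Lambda(\beta)>0$, then
\begin{equation}\label{eq:decay}
\mu(R)=\int_1^2w(R\sigma)\de\sigma\le CR^{-\beta}\quad\text{for large }R .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: blow-down.} By Theorem~\ref{res:known}(iii), any limit $P_\infty$ of $P/R_j$ is a non-empty minimal cone contained in $O$. We rotate it continuously until its closure first meets $\Co\setminus\{0\}$, which may happen at the start. By~\eqref{eq:touch_out} with $U=O$, the rotated cone equals $O$. Thus $|P_\infty\cap B_1|=|O\cap B_1|$, and so $P_\infty=O$.

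By Theorem~\ref{res:known}(i) and (v), the function $w$ exists, and $w_R(\sigma)=w(R\sigma)/R$ tends to zero in $C^\infty_{\rm loc}((0,+\infty))$. Since $P\ne O$, \eqref{eq:touch_out} also gives $w>0$.

\emph{Step 2: a Harnack inequality.} Let $\phi\in C^\infty_c((0,+\infty))$ be positive somewhere and, for large $R$, let
\[
\eps=\min_{\{\phi>0\}}\frac{w_R}\phi=\frac{w_R(\sigma_0)}{\phi(\sigma_0)} .
\]
Then $\eps\to0^+$ as $R\to+\infty$, $P/R\subset O_{\eps\phi}$, and the two boundaries touch where $\sigma=\sigma_0$. By~\eqref{eq:touch_out} and~\eqref{eq:linear}, for every compact interval $I\subset(0,+\infty)$ there is $c=c(I,\phi)>0$ such that
\begin{equation}\label{eq:contact}
0\le c\int_I(w_R-\eps\phi)\de\sigma\le\eps\big(o(1)-\Jac\phi(\sigma_0)\big)\quad\text{as }R\to+\infty .
\end{equation}
If we take $\phi=1$ on $I$, then $\eps\le\min_Iw_R$. Therefore
\begin{equation}\label{eq:harnack}
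\int_Iw_R\de\sigma\le C_I\min_Iw_R\quad\text{for large }R .
\end{equation}

\emph{Step 3: iteration.} By Lemma~\ref{res:symbol}(i), there are $\beta<\beta_1<\beta_2<\beta_0$ with $\Lambda(\beta_1)>\Lambda(\beta_2)>0$. The function $\psi=\sigma^{-\beta_1}-\sigma^{-\beta_2}$ has the sign of $\sigma-1$, and $\Jac\psi\ge c\,\sigma^{-\beta_1-1-s}$ for $\sigma\ge1$.

For large $T$, let $\phi=\eta\psi$, where $\eta$ is smooth, $0\le\eta\le1$, $\eta=1$ on $[1/2,T]$ and $\supp\eta\subset[1/4,2T]$. The difference $\phi-\psi$ vanishes on $[1/2,T]$ and is at least $-\sigma^{-\beta_1}\chi_{\{\sigma>T\}}$. Hence
\[
\Jac\phi(\sigma)\ge c\,\sigma^{-\beta_1-1-s}-CT^{-\beta_1-1-s}\quad\text{for }1\le\sigma\le T/2 .
\]
So $\Jac\phi>0$ on $[1,\vartheta T]$ for some $\vartheta\in(0,1/2)$ independent of $T$. By~\eqref{eq:contact}, if $R$ is large in terms of $T$, then $\sigma_0\in[\vartheta T,2T]$. Using~\eqref{eq:harnack} at scale $TR$ with $I=[\vartheta,2]$, we find
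\[
\mu(R)\ge R\eps\int_1^2\psi\de\sigma=c\,\frac{w(R\sigma_0)}{\phi(\sigma_0)}\ge c'\,T^{\beta_1}\mu(TR),
\]
where $c'>0$ does not depend on $T$. We fix $T$ such that $c'T^{\beta_1}\ge T^\beta$. Then $\mu(TR)\le T^{-\beta}\mu(R)$ for all large $R$, which yields~\eqref{eq:decay}.
\end{proof}

\section{Entire solutions}\label{sec:entire}

In this section, we reduce Theorem~\ref{res:main} to the existence of a barrier.

\subsection{Assumptions on the barrier}

We consider a function $F\in C^2(\R^n)$ and a number $k>2$. We ask $F$ to be \emph{homogeneous},
\begin{equation}\label{H:hom}\tag{Hom}
F\text{ is odd, positive in $O$ and homogeneous of degree }k,
\end{equation}
and to be a \emph{subsolution far from the origin},
\begin{equation}\label{H:sub}\tag{Sub}
\Hs F\le0\quad\text{in }O\setminus B_1 .
\end{equation}
We also ask its \emph{degree} not to be too large,
\begin{equation}\label{H:deg}\tag{Deg}
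k-2<\beta_0\quad\text{and}\quad\Lambda(k-2)>0 .
\end{equation}

\begin{theorem}[From barriers to solutions]\label{res:criterion}
If \eqref{H:hom}, \eqref{H:sub} and~\eqref{H:deg} hold, then there is a non-affine odd function $v\in C^\infty(\R^n)$ such that $E_v$ is minimal and $\Hs v=0$.
\end{theorem}

Throughout the section we set $M=\max_{\overline{B_1}}F>0$.

\subsection{A generalized solution}

We first allow the solution to take infinite values.

\begin{proposition}[Generalized solution]\label{res:generalized}
If \eqref{H:hom} and~\eqref{H:sub} hold, then there is an odd, lower semicontinuous function $v\colon\R^n\to[-\infty,+\infty]$ such that $E_v$ is minimal,
\begin{equation}\label{eq:normal}
v\ge0\ \text{in }O,\qquad|v|\le1\ \text{in }B_1,\qquad\partial E_v\cap\{|\tau|=1\}\ne\emptyset .
\end{equation}
\end{proposition}

\begin{proof}
Let $u_R$ be the function given by Theorem~\ref{res:graphs}(i) with datum $F$. It is odd by uniqueness. We claim that
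\begin{equation}\label{eq:lower}
u_R\ge\max\{0,F-M\}\quad\text{in }O .
\end{equation}
Let $\bar u$ be the continuous extension of $u_R|_{B_R}$ to $\overline{B_R}$. For $f\in\{0,F\}$, let $\delta$ be the maximum of $f-\bar u$ on $\overline O\cap\overline{B_R}$, attained at $x$, and suppose that $\delta>0$. Then $x\in O$, because $f$ and $\bar u$ vanish on $\Co$. Moreover, $u_R\ge f-\delta$ in all of $O$, and $X=(x,f(x)-\delta)\in\partial E_{u_R}$.

The set $E_{u_R}$ is a supersolution near $X$. This is clear if $|x|<R$. If $|x|=R$, then $X$ lies strictly below the graph of $F$. So, near $X$, the complement of $E_{u_R}$ is contained in $B_R\times\R$, and every enlargement of $E_{u_R}$ near $X$ is an admissible competitor.

Theorem~\ref{res:comparison} now gives $\Hs f(x)>0$. For $f=0$ this is absurd, so $\bar u\ge0$ in $O\cap\overline{B_R}$. For $f=F$ it forces $|x|<1$ by~\eqref{H:sub}, so $\delta\le F(x)\le M$. This proves~\eqref{eq:lower}.

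By symmetry, $u_R(0)=0$ and $\nabla u_R(0)=0$. By~\eqref{eq:lower} and $k>1$, there is a point $\bar x\in O$, independent of $R$, with $u_R(\bar x)>|\bar x|$. Hence, for $R>|\bar x|$,
\[
\lambda_R=\sup\{\lambda>0:|u_R(x)|\le|x|\text{ for all }x\in B_\lambda\}\in(0,|\bar x|] .
\]
The function $v_R=u_R(\lambda_R\,\cdot)/\lambda_R$ satisfies $|v_R|\le1$ in $\overline{B_1}$, with equality at some point of $\partial B_1$. Since $R/\lambda_R\to+\infty$, Theorem~\ref{res:known}(i) provides a sequence of sets $E_{v_R}$ converging to an open minimal set $E$. Every downward translate of $E$ is contained in $E$, so $E=E_v$ with $v$ lower semicontinuous. Oddness and~\eqref{eq:normal} pass to the limit.
\end{proof}

\subsection{Finiteness}

Let $v$ be as in Proposition~\ref{res:generalized}. As $h\to+\infty$, the sets $E_{v-h}$ converge to $P\times\R$, where $P=\{v=+\infty\}$ up to a negligible set. By Theorem~\ref{res:known}(i) and (ii), $P$ is minimal. By~\eqref{eq:normal} and oddness, $P\subset O\setminus B_1$.

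\begin{lemma}[Fast growth]\label{res:growth}
If \eqref{H:hom} and~\eqref{H:deg} hold and $P\ne\emptyset$, then $v(x)/F(x)\to+\infty$ as $|x|\to+\infty$ in $O$.
\end{lemma}

\begin{proof}
By~\eqref{H:deg} and Lemma~\ref{res:symbol}(i), there are $k-2<\alpha<\beta<\beta_0$ with $\Lambda(\beta)>0$. We apply Theorem~\ref{res:decay} to $P$ and write again $w_R(\sigma)=w(R\sigma)/R$.

The set $E_v$ contains $P\times\R$ and is disjoint from $P^*\times\R$, where $P^*=\{x^*:x\in P\}$. Hence $E_v/R\to O\times\R$. By Theorem~\ref{res:known}(i) and (v), for large $R$,
\[
E_v/R=\{d>W_R(\sigma,\tau)\}\quad\text{in }\{1\le\sigma\le2,\ |\tau|\le1\},
\]
where $W_R$ is bounded in every $C^j$, uniformly in $R$. The above inclusions give $|W_R|\le w_R$, and oddness gives $W_R(\sigma,0)=0$.

By~\eqref{eq:decay}, the $L^1$ norms of $W_R$ and of $w_R|_{[1,2]}$ are at most $CR^{-1-\beta}$. For each $\vartheta<1$, the interpolation inequality $\|W\|_{C^1}\le C\|W\|_{L^1}^\vartheta\|W\|_{C^j}^{1-\vartheta}$ holds with $j$ large enough. Therefore
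\[
\|\partial_\tau W_R\|_{L^\infty}+w_R(1)\le CR^{-1-\alpha} .
\]

Now let $x\in O$ with $R=\sigma(x)$ large and $v(x)<+\infty$. Then $v(x)\ge0$ and $(x,v(x))\notin E_v$. If $v(x)\le R$, then
\[
d(x)\le R\,W_R(1,v(x)/R)\le CR^{-1-\alpha}v(x).
\]
If $v(x)>R$, we use $x\notin P$ to get $d(x)\le R\,w_R(1)\le CR^{-1-\alpha}v(x)$ again. Since $F$ vanishes on $\Co$, \eqref{H:hom} gives $F(x)\le CR^{k-1}d(x)$. Thus $F(x)\le CR^{k-2-\alpha}v(x)$, and the exponent is negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res:criterion}]
Suppose that $P\ne\emptyset$. For $\lambda\ge1$, let $F_\lambda(x)=F(\lambda x)/\lambda=\lambda^{k-1}F(x)$. We claim that
\begin{equation}\label{eq:trap}
v\ge F_\lambda-M\quad\text{in }O .
\end{equation}
The set $\{x\in O:F_\lambda(x)-v(x)\ge M\}$ is contained in the closed set $\{F_\lambda\ge M\}\subset O$. It is closed because $v$ is lower semicontinuous, and bounded by Lemma~\ref{res:growth}. So, if~\eqref{eq:trap} fails, then $F_\lambda-v$ attains its maximum $\delta>M$ over $O$ at some point $x$, and Theorem~\ref{res:comparison} gives
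\[
\lambda^s\,\Hs F(\lambda x)=\Hs F_\lambda(x)>0 .
\]
On the other hand, $F(\lambda x)\ge\lambda\delta>M$, so $|\lambda x|>1$. This contradicts~\eqref{H:sub} and proves~\eqref{eq:trap}. Letting $\lambda\to+\infty$, we get $v=+\infty$ in $O$, against~\eqref{eq:normal}.

Hence $P=\emptyset$, that is, $E_{v-h}\to\emptyset$ as $h\to+\infty$. By the convergence of the boundaries in Theorem~\ref{res:known}(i), $v$ is locally bounded from above. Being odd, it is locally bounded. By Theorem~\ref{res:graphs}(ii), $v$ is smooth and $\Hs v=0$. The only odd affine function is $0$, and $v\not\equiv0$ by the last condition in~\eqref{eq:normal}.
\end{proof}

\section{Barriers}\label{sec:barriers}

In this section, we exhibit two functions satisfying~\eqref{H:hom} and~\eqref{H:sub}. Functions of the same two types serve as subsolutions in the local theory, see~\cite{DP09} and~\cite{BDG69}, respectively.

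\subsection{Dimension eighteen}

The first barrier does not depend on $s$.

\begin{theorem}[Barrier for all $s$]\label{res:eighteen}
Let $m=9$, $s\in(0,1)$ and $F(x)=r_1^3-r_2^3$. Then $\Hs F\le0$ in $O$.
\end{theorem}

The proof needs two lemmas. Let $\ell=\varphi'/\varphi$, with $\varphi$ as in~\eqref{eq:phi} and $m=9$. For $z>0$ we have $0<\ell(z)<1$. Since $\varphi''+8\varphi'/z=\varphi$,
\begin{equation}\label{eq:riccati}
\ell'=1-\ell^2-\frac{8\ell}z,\qquad\ell(z)=\frac z9+o(z)\quad\text{as }z\to0^+ .
\end{equation}

\begin{lemma}[A pointwise inequality]\label{res:pointwise}
For all $y,z>0$,
\[
\ell(z)\,y^4-y^2-2y+2\ell(z)+\frac{12}z>0 .
\]
\end{lemma}

\begin{proof}
The left-hand side equals
\[
\frac{(\ell y^2-1)^2}\ell+(y-1)^2+\frac{12}z-\frac{(1-\ell)(1+2\ell)}\ell .
\]
So it suffices to show that $\zeta(z)=\frac{12\ell}{(1-\ell)(1+2\ell)}>z$. This is true for small $z$ by~\eqref{eq:riccati}. At a first point where $\zeta(z)=z$ we would have $\zeta'\le1$. But at such a point \eqref{eq:riccati} gives $\ell'=(1-\ell)^2/3$, so
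\[
\zeta'=\frac{12(1+2\ell^2)}{(1-\ell)^2(1+2\ell)^2}\,\ell'=\frac{4(1+2\ell^2)}{(1+2\ell)^2}>1 .\qedhere
\]
\end{proof}

\begin{lemma}[Gaussian kernels]\label{res:gaussian}
Let $\xi$ be a standard Gaussian vector in $\R^9\times\R^9$. Let $\Psi\in C^2(\R)$ be odd and increasing, with $\Psi,\Psi',\Psi''$ bounded. If $F=r_1^3-r_2^3$, then
\[
\Ex\,\Psi\big(F(x+\xi)-F(x)\big)\ge0\quad\text{for all }x\in O .
\]
\end{lemma}

\begin{proof}
Let $\varrho_i=|x_i+\xi_i|$, $Z=\varrho_1^3-\varrho_2^3-r_1^3+r_2^3$ and $G(r_1,r_2)=\Ex\,\Psi(Z)$. By symmetry, $G(r,r)=0$. By continuity, it suffices to consider $r_2>0$. The density of $(\varrho_1,\varrho_2)$ is
\[
p=c\prod_{i=1}^2\varrho_i^8\,e^{-(\varrho_i^2+r_i^2)/2}\,\varphi(r_i\varrho_i).
\]
Given $(\varrho_1,\varrho_2)$, the cosine of the angle between $x_i$ and $x_i+\xi_i$ has mean $\ell_i=\ell(r_i\varrho_i)$. Differentiating under the expectation, we thus get
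\begin{equation}\label{eq:derivative}
\frac13\left(\frac{\partial_{r_1}G}{r_1^3}-\frac{\partial_{r_2}G}{r_2^3}\right)=\sum_{i=1}^2\Ex\left[\Psi'(Z)\,\frac{\varrho_i^2\ell_i-r_i^2}{r_i^3}\right].
\end{equation}
The vector field $\varrho_1^{-2}\partial_{\varrho_1}+\varrho_2^{-2}\partial_{\varrho_2}$ annihilates $Z$. Hence
\begin{equation}\label{eq:parts}
0=\sum_{i=1}^2\iint\partial_{\varrho_i}\big(\varrho_i^{-2}\,\Psi'(Z)\,p\big)\de\varrho_1\de\varrho_2=\sum_{i=1}^2\Ex\left[\frac{\Psi'(Z)}{\varrho_i^2}\left(\frac6{\varrho_i}-\varrho_i+r_i\ell_i\right)\right].
\end{equation}
We add twice~\eqref{eq:parts} to~\eqref{eq:derivative}. With $y_i=\varrho_i/r_i$ and $z_i=r_i\varrho_i$, the result is
\[
\frac13\left(\frac{\partial_{r_1}G}{r_1^3}-\frac{\partial_{r_2}G}{r_2^3}\right)=\sum_{i=1}^2\Ex\left[\frac{\Psi'(Z)}{r_iy_i^2}\left(\ell_iy_i^4-y_i^2-2y_i+2\ell_i+\frac{12}{z_i}\right)\right],
\]
which is non-negative by Lemma~\ref{res:pointwise}. So $G$ is non-decreasing in $r_1$ along each curve $r_1^4+r_2^4=\text{const}$. As $G$ vanishes on the diagonal, $G\ge0$ for $r_1>r_2$.
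\end{proof}

\begin{proof}[Proof of Theorem~\ref{res:eighteen}]
Fix $x\in O$ and let $h(z)=F(x+z)-F(x)$. Then
\[
\Hs F(x)=-\frac12\int_{\R^n}\int_{-h(-z)}^{h(z)}K(z,\tau)\de\tau\de z .
\]
This integral converges absolutely, since $h(z)+h(-z)=O(|z|^2)$ near the origin. Let $\Psi_t(h)=\int_0^h\gamma^1_t(\tau)\de\tau$. By~\eqref{eq:gauss} and Fubini's Theorem,
\[
\Hs F(x)=-c_{n,s}\int_0^{+\infty}\Ex\,\Psi_t\big(F(x+\sqrt t\,\xi)-F(x)\big)\,\frac{\de t}{t^{1+s/2}} .
\]
Each expectation is non-negative by Lemma~\ref{res:gaussian}, applied at the point $x/\sqrt t$ to the function $\Psi_t(t^{3/2}\,\cdot)$.
\end{proof}

\subsection{Dimension eight}

The second barrier is obtained by perturbation from the local case. The error has to be uniform in the slope of the graph and has to vanish linearly on the cone.

\begin{theorem}[Barrier for $s$ close to $1$]\label{res:eight}
Let $m=4$ and $F(x)=(r_1^2-r_2^2)\,|x|^{3/2}$. If $s$ is close enough to $1$, then $\Hs F\le0$ in $O\setminus B_1$.
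\end{theorem}

\begin{proof}
Here $n=8$ and $k=7/2$. For $b\in[0,1]$, let $U_b=\{(y,\tau):b\tau<F(y)\}$. Since $E_F/\lambda=U_b$ for $b=\lambda^{1-k}$, it suffices to show that $H_{U_b}\le0$ at $X=(x,F(x)/b)$ whenever $x\in O$, $|x|=1$ and $b\in(0,1]$. In polar coordinates,
\begin{gather*}
H_{U_b}(X)=\int_0^{+\infty}\frac{a(x,b,\rho)}{\rho^{1+s}}\de\rho,\\
a(x,b,\rho)=\int_{S^n}\sgn\left(b\,\omega_{n+1}-\frac{F(x+\rho\omega')-F(x)}\rho\right)\de\omega,
\end{gather*}
where $\omega=(\omega',\omega_{n+1})$. All the constants below are independent of $x$, $b$ and $s\in[1/2,1)$.

\emph{Step 1: small radii.} For $|x|=1$, $b\in[0,1]$ and small $|\rho|$, the argument of $\sgn$ is smooth in all variables. At $\rho=0$ it is a non-zero linear function of $\omega$, because $\nabla F(x)\ne0$. By the Implicit Function Theorem, $a=\rho\,\tilde a$ with $\tilde a$ smooth. Moreover, $\tilde a(x,b,0)$ is a positive dimensional multiple of the classical mean curvature
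\[
-\frac{b^2\Delta F+|\nabla F|^2\Delta F-D^2F(\nabla F,\nabla F)}{(b^2+|\nabla F|^2)^{3/2}} .
\]
On the unit sphere we have $|\nabla F|^2=k^2F^2+4(1-F^2)$, $\Delta F=(k-2)(k+8)F$ and
\begin{align*}
|\nabla F|^2\Delta F-D^2F(\nabla F,\nabla F)&=F\big[(7k-16)k^2F^2+4(k-3)(4-k)(1-F^2)\big]\\
&=F\left[\tfrac{833}8F^2+1-F^2\right].
\end{align*}
Hence $\tilde a(x,b,0)\le-2cF(x)$ for $x\in O$, with $c>0$. By symmetry, $\tilde a(x,b,\rho)=0$ for $x\in\Co$, and $F(x)$ is comparable to the distance of $x$ from $\Co$. Therefore $|\tilde a(x,b,\rho)-\tilde a(x,b,0)|\le C\rho F(x)$, and there is $\rho_1>0$ such that
\begin{equation}\label{eq:near}
a(x,b,\rho)\le-c\,\rho\,F(x)\quad\text{for }0<\rho\le2\rho_1 .
\end{equation}

\emph{Step 2: large radii.} Let $\eta$ be smooth, with $0\le\eta\le1$, $\eta=0$ on $[0,\rho_1]$ and $\eta=1$ on $[2\rho_1,+\infty)$. For $|x|\le1$ and $h\in\R$, let
\[
\Phi(x,h)=\int_{\R^{n+1}}\eta\big(|(y-x,\tau)|\big)\,K(y-x,\tau)\,\sgn\big(b\tau+h-F(y)\big)\de y\de\tau .
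\]
The truncated kernel has integrable gradient, so $\Phi$ is Lipschitz in $x$.

To treat the variable $h$, note that $|\nabla F|\ge c|y|^{k-1}$ and $k<n$. Summing over dyadic annuli, we get
\[
|\{y\in B_\rho:F(y)\in J\}|\le C\rho^{n-k}|J|
\]
for every interval $J$ and every $\rho>0$. So, for $\rho\ge\rho_1$, the region $\rho\le|(y-x,\tau)|\le2\rho$ contributes at most $C\rho^{-k-s}|h-h'|$ to $|\Phi(x,h)-\Phi(x,h')|$. Hence $\Phi$ is also Lipschitz in $h$.

By symmetry, $\Phi(\cdot,0)=0$ on $\Co$. Thus
\begin{equation}\label{eq:far}
|\Phi(x,F(x))|\le CF(x)\quad\text{for }x\in O,\ |x|=1 .
\end{equation}

\emph{Step 3: conclusion.} By~\eqref{eq:near} and~\eqref{eq:far},
\[
H_{U_b}(X)=\int_0^{2\rho_1}(1-\eta(\rho))\,\frac{a(x,b,\rho)}{\rho^{1+s}}\de\rho+\Phi(x,F(x))\le\left(C-\frac{c\,\rho_1^{1-s}}{1-s}\right)F(x),
\]
which is negative for $s$ close to $1$.
\end{proof}

\subsection{Conclusion}

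We now combine the barriers with Theorem~\ref{res:criterion}.

\begin{proof}[Proof of Theorem~\ref{res:main}]
Let $n=18$ and $s\in(0,1)$. The function in Theorem~\ref{res:eighteen} satisfies~\eqref{H:hom} and~\eqref{H:sub} with $k=3$, and \eqref{H:deg} holds by Lemma~\ref{res:symbol}(ii).

Let $n=8$ and $s$ be close to $1$. The function in Theorem~\ref{res:eight} satisfies~\eqref{H:hom} and~\eqref{H:sub} with $k=7/2$, and \eqref{H:deg} holds by Lemma~\ref{res:symbol}(iii).

In both cases Theorem~\ref{res:criterion} gives the required solution. In higher dimensions, we extend it constantly in the additional variables and apply Theorem~\ref{res:known}(ii) and Theorem~\ref{res:graphs}(ii).
\end{proof}

\begin{remark}[On the dimension]
Theorem~\ref{res:criterion} holds for every $s$, and \eqref{H:deg} is automatic for $k=3$ and $n\ge6$. So, to lower the dimension in Theorem~\ref{res:main}(a), it would be enough to find a function of degree $3$ satisfying~\eqref{H:hom} and~\eqref{H:sub} in a lower dimension.
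\end{remark}

\end{document}
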